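\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{questions}{Questions}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\VV}{\mathbb V}
\newcommand{\rG}{\mathrm G}
\newcommand{\rH}{\mathrm H}
\newcommand{\rU}{\mathrm U}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cE}{\mathcal E}
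\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{A universality theorem for higher rank Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A higher rank Teichm\"uller space is a connected component of a character variety all of whose points are discrete and faithful representations. For surface groups, such components are expected to occur for only a short list of Lie groups, and the known ones have a very particular structure. We show that for word hyperbolic groups both restrictions disappear. Let $\rG$ be any non-complex simple Lie group of real rank at least $100$, and let $Z$ be any compact connected component of a real algebraic set. We construct a torsion-free hyperbolic group whose $\rG$-character variety has a connected component that is homeomorphic to $Z$ and consists entirely of faithful, Zariski dense Anosov representations. In particular, every closed connected smooth manifold is a higher rank Teichm\"uller space. The same holds for $\Sp(p,q)$ with $p\geq10$ and $q\geq1$. We also show that every simple Lie group of real rank at least $100$ contains a locally rigid, Zariski dense Anosov subgroup.
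\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns two basic questions about higher rank Teichm\"uller spaces: which Lie groups have them, and what they can look like. We study these questions for arbitrary word hyperbolic groups. For compact components and simple Lie groups of large rank, we determine exactly which Lie groups occur, and we show that the topology of the component can be prescribed.

Let $\Gamma$ be a finitely generated group and $\rG$ a connected simple Lie group with finite center. The character variety $\cX(\Gamma,\rG)$ is the space of conjugacy classes of reductive representations $\Gamma\to\rG$. We call a connected component of $\cX(\Gamma,\rG)$ a \emph{higher rank Teichm\"uller space} if all of its points are discrete and faithful. Uninteresting examples arise by twisting a rigid representation by its compact centralizer, so one asks for components containing Zariski dense representations.

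For a closed surface group, the known examples are the Hitchin components \cite{Hit,Lab,FG}, the components of maximal representations \cite{BIW}, and the components of $\Theta$-positive representations \cite{GW,GLW}. Positive structures exist only for split groups, Hermitian groups of tube type, groups locally isomorphic to $\mathrm{SO}(p,q)$, and four exceptional groups. Bradlow, Collier, Garc\'ia-Prada, Gothen and Oliveira \cite{BCGGO} recovered this list from their magical $\mathfrak{sl}_2$-triples. They parameterized the associated Cayley components by Higgs bundles, and conjectured that these and the maximal components are the only higher rank Teichm\"uller spaces of surface groups. Each Cayley component is irreducible and has a nonzero vector space as a factor.

Wienhard \cite[\S14]{Wie} proposed extending the theory beyond surface groups. For manifolds of higher dimension there are two general families. One comes from convex projective structures, by Benoist \cite{Ben}. The other comes from pseudo-Riemannian hyperbolic geometry, by Barbot \cite{Bar} and Beyrer--Kassel \cite{BK}. The target groups are $\mathrm{PGL}_n\R$ and $\mathrm{PO}(p,q)$, which again have positive structures. One might therefore hope that a Lie theoretic classification persists. Our main result shows that it does not.

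\begin{theoremA}[Theorem \ref{thm main}]
Let $\rG$ be a connected simple Lie group with finite center. Assume that either
\begin{enumerate}
\item $\rG$ is not complex and has real rank at least $100$, or
\item $\rG$ is locally isomorphic to $\Sp(p,q)$ with $p\geq10$ and $q\geq1$.
\end{enumerate}
Let $Z$ be a compact connected component of a real algebraic set. Then there are a torsion-free word hyperbolic group $\Gamma$ and a map
\[\Psi:Z\longrightarrow\cX(\Gamma,\rG)\]
which is a homeomorphism onto a connected component. Every representation in this component is faithful, Anosov and Zariski dense.
\end{theoremA}

Here $\Sp(p,q)$ is the isometry group of $\HH^{p,q}$. Zariski density refers to the image in the adjoint group, viewed as a real algebraic group.

\begin{remark}
The Lie group is chosen before $Z$, so one Lie group realizes all these spaces, in all dimensions. They may be singular or reducible. The theorem covers groups such as $\mathrm{SL}_n\HH$, and $\mathrm{SU}(p,q)$ with $p\neq q$, which have no positive structure. It also covers $\Sp(p,q)$, whose surface group character variety is connected \cite{GO}.
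\end{remark}

The exclusion of complex groups is necessary. This gives a classification in large rank.

\begin{theoremB}[Corollary \ref{cor classification}]
Let $\rG$ be a connected simple Lie group with finite center and real rank at least $100$. The following are equivalent:
\begin{enumerate}
\item $\rG$ is not complex;
\item for some finitely generated group $\Gamma$, the space $\cX(\Gamma,\rG)$ contains a compact higher rank Teichm\"uller space with more than one point;
\item every closed connected smooth manifold is homeomorphic to a higher rank Teichm\"uller space of Zariski dense Anosov representations into $\rG$.
\end{enumerate}
\end{theoremB}

When $Z$ is a point, the construction works for complex groups too.

\begin{theoremC}[Corollary \ref{cor rigid}]
Every connected simple Lie group with finite center and real rank at least $100$ contains a torsion-free, Zariski dense Anosov subgroup which is locally rigid.
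\end{theoremC}

The proof turns a mechanical linkage into a discrete group. We first encode $Z$ by a \emph{Gram system}, that is, by prescribing some of the Hermitian products among finitely many unknown frames (\S\ref{sec gram}). We then associate to the system a finite configuration of \emph{joints} and \emph{bars}. Each joint carries a uniform lattice of $\Sp(1,1)$, each bar carries a uniform lattice of $\Sp(3,1)$, and $\Gamma$ is their amalgam (\S\ref{sec group}). The bar lattices are locally rigid in every Lie group, so deforming a representation of $\Gamma$ amounts to moving the linkage (\S\ref{sec main}).

The main difficulty is to keep the representation discrete on the whole component. For this we place the configuration in general position in a fixed copy of $\HH^{7,1}$, and we let the Gram system act, at a small scale, in the orthogonal complement. Bars then never collide, and for deep congruence lattices we obtain a singular value gap that is uniform over $Z$ (\S\ref{sec anosov}). A second difficulty is that bars can only prescribe quaternionic products. To reach every $\rG$, we make the linkage solve the multiplication table of the matrix algebra defining $\rG$.

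Several ingredients have a history. Universality theorems begin with Mn\"ev \cite{Mn}. Kapovich--Millson proved such theorems for linkages \cite{KM2}, and for representation varieties of Artin groups and of $3$-manifold groups \cite{KM1,KM3}. These results make no assertion about discreteness or faithfulness. We take from this tradition the reduction of polynomial equations to elementary steps, and the von Staudt constructions of \S\ref{subsec quaternionic}. Rigidity of quaternionic hyperbolic lattices has been used to control representations of amalgams and free products by Canary--Stover--Tsouvalas \cite{CST}, Douba--Tsouvalas \cite{DoT} and Tsouvalas \cite{Ts}. Passing to deep finite index subgroups in order to combine discrete groups is the method of Gitik \cite{Git} and Baker--Cooper \cite{BaC}. Versions for Anosov groups are due to Dey--Kapovich--Leeb \cite{DKL} and Dey--Tsouvalas \cite{DeT}. We need an amalgam along a configuration with cycles, with estimates uniform in a family, and we prove this directly.

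We close with the limits of the result. The groups $\Gamma$ are built for the purpose. Nothing here decides the conjectures of \cite{BCGGO} for surface groups, or the analogous classification for closed aspherical manifolds. The bound $100$ is not optimal, and compactness of $Z$ is used in an essential way.

\begin{questions}
\begin{enumerate}
\item Does Theorem A hold for noncompact components of real algebraic sets?
\item Does it hold for every non-complex simple Lie group containing a subgroup locally isomorphic to $\Sp(3,1)$ as a proper subgroup?
\end{enumerate}
\end{questions}

\section{Classical groups and quaternionic subgroups}\label{sec classical}

\subsection{Hermitian modules}
Let $(D,*)$ be one of the real algebras with involution in the table below, with its obvious rational structure. A \emph{Hermitian module} is a free right $D$-module of finite rank with a nondegenerate Hermitian form. We write $x^*$ for the adjoint of a map between Hermitian modules, and $D^{p,q}$ for $D^{p+q}$ with the form $\diag(I_p,-I_q)$.

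The Lie algebra of the unitary group $\rU(D^{p,q})$ is reductive. Its derived algebra $\fg$ is as follows, with $n=p+q$.
\begin{center}
\begin{tabular}{|c|c|c||c|c|c|}\hline
$D$&$*$&$\fg$&$D$&$*$&$\fg$\\\hline
$\R$&identity&$\mathfrak{so}(p,q)$&$\R\times\R$&$(a,b)\mapsto(b,a)$&$\mathfrak{sl}_n\R$\\
$\C$&conjugation&$\mathfrak{su}(p,q)$&$\HH\times\HH$&$(a,b)\mapsto(\bar b,\bar a)$&$\mathfrak{sl}_n\HH$\\
$\HH$&conjugation&$\mathfrak{sp}(p,q)$&$\C$&identity&$\mathfrak{so}_n\C$\\
$M_2(\R)$&adjugate&$\mathfrak{sp}_{2n}\R$&$M_2(\C)$&adjugate&$\mathfrak{sp}_{2n}\C$\\
$\HH$&$a\mapsto i\bar ai^{-1}$&$\mathfrak{so}^*_{2n}$&$\C\times\C$&$(a,b)\mapsto(b,a)$&$\mathfrak{sl}_n\C$\\\hline
\end{tabular}
\end{center}
In the seven non-complex cases, the central self-adjoint elements of $D$ are the real numbers. By the classification of simple Lie algebras, each group $\rG$ in the introduction has Lie algebra $\fg$ for some $\VV=D^{p,q}$ in one of two cases.
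\begin{itemize}
\item[(I)] $p\geq61$ and $q\geq37$. We put $d=4$ and embed $\HH\subset M_4(\R)\subset M_d(D)$ by left multiplication.
\item[(II)] $D=\HH$ with conjugation, $p\geq10$ and $q\geq1$. We put $d=1$.
\end{itemize}
In both cases $\HH\subset M_d(D)$ is compatible with the involutions. A quaternionic Hermitian space $U$ thus gives a Hermitian module $\widehat U=U\otimes_\HH D^d$. An $\HH$-linear map gives a $D$-linear map, which we denote by the same letter. Set
\[M=\widehat{\HH^2}=D^{2d},\qquad A=\End_D(M),\qquad R=M_2(\HH)\subset A,\]
and let $B$ be the commutant of $R$ in $A$. Since $R$ is central simple over $\R$,
\begin{equation}\label{eq tensor}
A=R\otimes_\R B.
\end{equation}
The algebra $B$ is also the commutant of $\HH$ in $M_d(D)$. So its unitary group $\rU(B)$ acts isometrically on every $\widehat U$, commuting with all $\HH$-linear maps. We write $R_\Q$ and $A_\Q$ for the rational points of $R$ and $A$.

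In the statements below, ``close'' means that the output tends to the indicated limit when the input does.

\begin{lemma}\label{lem local}
Let $Q$ be a Hermitian module.
\begin{enumerate}
\item Let $y:D^m\to Q$ be surjective, or have $y^*y$ invertible. If $y'$ is close to $y$ and $y'^*y'=y^*y$, then $y'=gy$ for some $g\in\rU(Q)$ close to $1$.
\item A $*$-endomorphism of the real algebra $A$ which fixes $R$ pointwise and is close to the identity is conjugation by an element of $\rU(B)$ close to $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $ys=1$, put $g=y's$. Then $g^*g=1$ and $g^*y'=y$, as required. If $y^*y$ is invertible, let $e,e'$ be the orthogonal projections onto the images of $y,y'$, and put
\[g_1=y'(y^*y)^{-1}y^*+(1-e')(1-e).\]
Then $g_1$ is close to $1$, $g_1y=y'$ and $g_1^*g_1y=y$. Take $g=g_1(g_1^*g_1)^{-1/2}$, with the root defined by its power series.

(2) Derivations of the semisimple algebra $A$ are inner, so the map is conjugation by some $b$ close to $1$. The hypotheses give $b\in B$ and $b^*b$ central. Replace $b$ by $b(b^*b)^{-1/2}$.
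\end{proof}

\subsection{Quaternionic subgroups and their lattices}
Let $U$ have signature $(m,1)$ with $m\geq1$, and let $\rH\cong\Sp(m,1)$ be its isometry group. An isometric embedding $f:\widehat U\to\VV$ defines a homomorphism
\begin{equation}\label{eq phi}
\varphi_f:\rH\longrightarrow\rU(\VV),\qquad\varphi_f(g)=1+f(g-1)f^*.
\end{equation}
Its differential takes values in $\fg$. Since $\rH$ is simply connected, there is a unique homomorphism $\rho_f:\rH\to\rG$ with the same differential.

\begin{lemma}\label{lem commutant}
If $\rho_f$ and $\rho_{f'}$ agree on a lattice of $\rH$, then $f'=fb$ for a unique $b\in\rU(B)$. Conversely, $\rho_{fb}=\rho_f$ for all $b\in\rU(B)$.
\end{lemma}
\begin{proof}
By the Borel density theorem \cite{Bor}, the two adjoint actions of $\rH$ on $\fg$ agree. Hence the differentials agree and $\varphi_f=\varphi_{f'}$. Evaluating at $-1$ gives $ff^*=f'f'^*$. So $f'=fb$, where $b=f^*f'$ is unitary and commutes with $\rH$. As $\rH$ spans $\End_\HH(U)$ over $\R$, we have $b\in B$. The converse is clear.
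\end{proof}

We use the following classical rigidity theorem.

\begin{theorem}\label{thm rigidity}
Let $\Lambda\subset\Sp(3,1)$ be a uniform lattice and $\rho:\Sp(3,1)\to\rG$ a continuous homomorphism. Every homomorphism $\Lambda\to\rG$ close to $\rho|_\Lambda$ is conjugate to $\rho|_\Lambda$ by an element close to $1$.
\end{theorem}

Indeed, $H^1(\Lambda,E)=0$ for every finite dimensional representation $E$ of $\Sp(3,1)$. This is due to Raghunathan \cite{Rag} for nontrivial irreducible $E$, and follows from property (T) \cite{Kos} for trivial $E$. Weil's criterion \cite{Weil} then applies with $E=\fg$.

\subsection{Anosov representations}\label{subsec anosov def}
Let $D_1=D$ if $D$ is simple, and let $D_1$ be its first factor otherwise. Let $W=D_1^{p+q}$ be the corresponding summand of $\VV$, viewed as a Euclidean space in the standard way. Put
\[k=d\dim_\R D_1.\]
For a $D$-linear operator on $\VV$, let $\sigma_1\geq\sigma_2\geq\cdots$ be its singular values on $W$.

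In each line of the table, $W$ is a sum of copies of the defining representation of $\fg$. In both cases (I) and (II), the function $\log(\sigma_k/\sigma_{k+1})$ is a simple restricted root evaluated on the Cartan projection. It therefore makes sense on $\rG$.

\begin{theorem}[\cite{KLP,BPS}]\label{thm dominated}
Let $\Gamma$ be finitely generated, with word length $|\cdot|$, and let $\rho:\Gamma\to\rG$ be a representation. Suppose there are $c,\lambda>0$ with $(\sigma_k/\sigma_{k+1})(\rho(\gamma))\geq ce^{\lambda|\gamma|}$ for all $\gamma$. Then $\Gamma$ is word hyperbolic and $\rho$ is Anosov. In particular, $\rho$ has discrete image.
\end{theorem}

\section{Gram systems}\label{sec gram}

Throughout, $Q=D^{p-7d,q-d}$, so that $\VV$ is the orthogonal sum of $\widehat{\HH^{7,1}}$ and $Q$.

\subsection{Presenting a space by a Gram system}

\begin{definition}\label{def gram}
A \emph{Gram system} $\cS$ is a finite system of equations in unknowns $x_i\in\Hom_D(M,Q)$, $i\in I$, consisting of:
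\begin{enumerate}
\item equations $x_i^*x_j=c_{ij}$ with $c_{ij}\in R_\Q$, for $(i,j)$ in a symmetric subset $\cE\subset I\times I$ containing the diagonal;
\item \emph{four-term equations} $(x_i+x_j)^*(x_{i'}+x_{j'})=0$, where $i,j,i',j'$ are distinct and $(i,j),(i',j')\in\cE$. Different four-term equations must have different sets $\{i,j,i',j'\}$.
\end{enumerate}
\end{definition}

If $x=(x_i)$ is a solution, then so is $gxb=(gx_ib)$ for all $g\in\rU(Q)$ and $b\in\rU(B)$.

\begin{definition}\label{def presents}
Let $Z$ be a nonempty compact metrizable space. A continuous family of solutions $x(\zeta)$, $\zeta\in Z$, \emph{presents} $Z$ if the following hold for every $\zeta$.
\begin{enumerate}
\item[(P1)] The images of the $x_i(\zeta)$ span $Q$. The products $x_i(\zeta)^*x_j(\zeta)$, together with $R$, generate the real algebra $A$.
\item[(P2)] Every solution close to $x(\zeta)$ equals $gx(\zeta')b$ with $(g,\zeta',b)$ close to $(1,\zeta,1)$.
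\item[(P3)] If $x(\zeta')=gx(\zeta)b$ with $g\in\rU(Q)$ and $b\in\rU(B)$, then $\zeta'=\zeta$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm gram}
Let $Z$ be a compact connected component of a real algebraic set. If $\fg$ is complex, assume that $Z$ is a point. Then $Z$ is presented by a family of solutions of a Gram system.
\end{theorem}

We may assume that $Z$ is a component of an algebraic set $Y\subset\R^r$ defined over $\Q$. To see this, regard the coefficients of the defining equations as parameters. Hardt's triviality theorem \cite[Theorem 9.3.2]{BCR}, applied over the real algebraic numbers, and the Tarski--Seidenberg principle show that we can make the coefficients algebraic without changing the homeomorphism type. Now replace a primitive element of their field by a new variable, subject to its minimal polynomial. Note that $Z$ is open in $Y$. If $\fg$ is complex, we take $r=0$.

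In each case we will list the maps $x_i(\zeta)$, and then impose \emph{every} equation of type (1) that holds for all $\zeta\in Z$.

\subsection{The proof in case (I)}
\emph{Equations in the algebra $A$.}
Choose a basis $e_1,\dots,e_m$ of $A_\Q$. For unknowns $t_1,\dots,t_m,s_1,\dots,s_r\in A$, let $\theta:A\to A$ be the linear map with $\theta(e_\beta)=t_\beta$. Consider the following conditions:
\begin{equation}\label{eq algebra system}
\begin{split}
&\theta\text{ is a $*$-homomorphism and is the identity on $R$};\\
&\text{each $s_j$ is self-adjoint and commutes with every $t_\beta$};\\
&(s_1,\dots,s_r)\text{ satisfies the equations of $Y$}.
\end{split}
\end{equation}
In the last line we order the factors of each monomial arbitrarily. These are finitely many noncommutative $*$-polynomial equations with coefficients in $R_\Q$. Each $\zeta\in Z$ gives the solution $t_\beta=e_\beta$, $s=\zeta$.

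Introduce a new symbol for each constant, sum, product and adjoint met in evaluating these polynomials. This gives a finite set $\cT$ of symbols, including $0$ and $\pm1$, and an equivalent system whose equations have the forms
\begin{equation}\label{eq elementary}
t=c\quad(c\in R_\Q)\qquad\text{and}\qquad\sum_{a=1}^3t_{(a)}^*t_{(-a)}=0\quad(t_{(\pm a)}\in\cT).
\end{equation}
Indeed, each of $u=t^*$, $u=t+t'$ and $u=(t^*)^*t'$ is an equation of the second form. Every symbol $t$ has a value $t(\zeta)$, which is continuous in $\zeta$.

\emph{The frames.}
We have $Q=D^{p',q'}$ with $p',q'\geq33$, and $M=D^8$. Choose $\nu_a:M\to Q$, for $a\in\{\pm1,\dots,\pm4\}$, spanning a standard summand $D^{32,32}$ and satisfying $\nu_a^*\nu_b=\delta_{a,-b}$. The orthogonal complement of this summand is spanned by rational isotropic vectors. So there are finitely many $w_j:M\to Q$ whose images span the complement, with $w_j^*w_j=0$ and $w_i^*w_j\in A_\Q$. Enlarge $\cT$ so that it contains symbols $t_{ij}$ for the linear expressions $\theta(w_i^*w_j)$.

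Let $J=\{\pm1,\pm2,\pm3\}$. Our list consists of the following expressions, with symbols evaluated at $\zeta$:
\begin{itemize}
\item the $w_j$, the $\nu_a$, and the differences $\nu_a-\nu_b$ for $a,b\in J$ with $a\neq\pm b$;
\item the \emph{registers} $\nu_4+\sum_{a\in S}\nu_at_{(a)}$, where $\emptyset\neq S\subset J$, $S\cap(-S)=\emptyset$ and $t_{(a)}\in\cT$;
\item the \emph{probes} $\nu_{-a}-\nu_{-4}t^*$, where $a\in J$ and $t\in\cT$.
\end{itemize}
Each of them satisfies $x^*x=0$, so $\cE$ contains the diagonal. For $i<j$ we also impose the four-term equation
\begin{equation}\label{eq four term}
\bigl(w_i+[\nu_4-\nu_1]\bigr)^*\bigl(w_j+[\nu_4+\nu_{-1}t_{ij}]\bigr)=0,
\end{equation}
in which each bracket is a single register. It holds for every $\zeta$, and the conditions of Definition \ref{def gram} are met.

The value of any symbol $t$ is the product $\nu_{-1}^*(\nu_4+\nu_1t)$. Taking $t=t_\beta$ gives (P1). Taking $t=s_j$ gives (P3), since real scalars are fixed under conjugation by $b$.

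\emph{Nearby solutions.}
Let $x'$ be a solution close to $x(\zeta)$. The maps $\nu'_a$ and $w'_j$ still span $Q$, because surjectivity is an open condition. Every other unknown $z'$ is orthogonal to all $w'_j$. Hence
\[z'=\sum_a\nu'_a\,(\nu_{-a}'^*z'),\]
since the difference of the two sides is orthogonal to a spanning family. Any coefficient in this expansion that is a constant of $R_\Q$ along the family is prescribed by $\cS$. So the differences, registers and probes of $x'$ have the same shape as before, with possibly new entries in place of the symbols.

Suppose a register has the symbol $t$ in position $a$, with new entry $P$. Let the probe for $(a,t)$ be $\nu'_{-a}-\nu'_{-4}P'$. Their orthogonality gives $P^*=P'$, so $P$ depends only on $(a,t)$. The register $\nu_4+\nu_at+\nu_bt$ is orthogonal to $\nu_{-a}-\nu_{-b}$. So the entries for $(a,t)$ and $(b,t)$ agree when $a\neq\pm b$, and hence for all $a,b\in J$.

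Each symbol therefore has a single new value. These values satisfy \eqref{eq elementary}, because the second equation there is the orthogonality of
\[\nu_4+\sum_{a=1}^3\nu_at_{(a)}\qquad\text{and}\qquad\nu_4+\sum_{a=1}^3\nu_{-a}t_{(-a)}.\]
We obtain a solution $(\theta,s)$ of \eqref{eq algebra system} close to $(\mathrm{id},\zeta)$. By \eqref{eq four term}, we also have $w_i'^*w_j'=\theta(w_i^*w_j)$.

By Lemma \ref{lem local}(2), after replacing $x'$ by $x'b$ with $b$ close to $1$, we may assume $\theta=\mathrm{id}$. The $s_j$ are then central and self-adjoint, hence real. They form a point $\zeta'\in Y$ close to $\zeta$, so $\zeta'\in Z$. Now all the products $x_i'^*x_j'$ agree with those of $x(\zeta')$, and Lemma \ref{lem local}(1) gives (P2).\qed

\subsection{The proof in case (II)}\label{subsec quaternionic}
Here $A=R$, $\rU(B)=\{\pm1\}$ and $Q=\HH^{p',q'}$ with $p'\geq3$.

\emph{Orthogonality relations.}
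Represent points and lines of the real projective plane by vectors in $\R^3=\operatorname{Im}\HH$, so that incidence is orthogonality. Encode a number $a$ by the point $(a,a)$ of the affine plane.

From $(a,a)$ and $(b,b)$, a vertical and a horizontal line produce $(a,b)$. The line of slope $-1$ through $(a,b)$ meets the first axis at $(a+b,0)$. The line through the origin and $(1,a)$ meets the vertical through $(b,b)$ at $(b,ab)$. One more vertical or horizontal line returns either result to the diagonal. For all real $a$ and $b$, each step joins two distinct points or intersects two distinct lines.

Evaluate the equations of $Y$ in this way, starting from the points $(\zeta_j,\zeta_j)$ and finitely many fixed rational vectors. Each step produces the normalized cross product of two independent vectors. We obtain unit vectors $u_1(\zeta),\dots,u_m(\zeta)$, continuous in $\zeta$.

Record the following orthogonality relations. The input points lie on the diagonal. Each new vector is orthogonal to the two that define it. The points encoding the values of the equations lie on the first axis. Any nearby tuple of unit vectors satisfying these relations is then $u(\zeta')$ for some $\zeta'\in Z$ close to $\zeta$.

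\emph{The frames.}
Identify a vector $z\in Q$ with the matrix $(z,0):\HH^2\to Q$. Our list consists of the standard basis of $Q$ and the following vectors of the definite subspace $\HH^3$:
\begin{itemize}
\item $(u,1,1)$, $(1,u,1)$, $(1,1,u)$, $(1,0,u)$ and $(0,1,u)$, for each $u=u_j(\zeta)$;
\item $(u,v,1)$ and $(1,1,u+v)$, for each recorded relation $u\perp v$. Here $v$ may be one of the fixed rational vectors.
\end{itemize}
All these vectors have constant rational square norm. We use no four-term equations. Properties (P1) and (P3) are clear.

In a nearby solution we may take the basis to be standard, by Lemma \ref{lem local}(1). The other unknowns are orthogonal to the basis vectors beyond the third, so they take values in $\HH^3$. Their second columns have norm zero, and therefore vanish. Their constant coordinates are prescribed.

The products among $(a_1,1,1)$, $(1,a_2,1)$ and $(1,1,a_3)$ give $\bar a_i+a_j=0$ for $i<j$. So $a_1=a_2=a_3$ is a pure quaternion $u'$, and $|u'|=1$. Pairing with the first two of these vectors shows that the next two unknowns are $(1,0,u')$ and $(0,1,u')$. Pairing with vectors of the latter kind identifies $(u',v',1)$. Pairing with this one identifies $(1,1,u'+v')$, whose prescribed norm gives $u'\perp v'$. Thus the $u'_j$ satisfy the recorded relations, and (P2) follows.\qed

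\section{The group associated to a Gram system}\label{sec group}

Fix a Gram system $\cS$ and a family $x(\zeta)$ presenting $Z$.

\subsection{Joints and bars}
Adjoin four new indices $0,1,2,3$ to $I$, obtaining a set $I'$. Let $(e_i)$ now denote the standard basis of $\Q^{I'}$. A \emph{link} is an unordered pair of one of two kinds:
\begin{itemize}
\item $\{e_i,e_j\}$, where $i,j\in I'\setminus\{0\}$ are distinct, and either $(i,j)\in\cE$ or $i\in\{1,2,3\}$;
\item $\{e_i+e_j,e_{i'}+e_{j'}\}$, for a four-term equation of $\cS$.
\end{itemize}
The \emph{joints} are the vectors $e_i$, and the sums $u+v$ over all links $\{u,v\}$. The \emph{bars} are the planes $\langle u,v\rangle$ for links $\{u,v\}$, and the planes $\langle e_0,v\rangle$ for joints $v\neq e_0$. We identify a joint with the line it spans. A \emph{cell} is a joint or a bar.

\begin{lemma}\label{lem cells}
Each bar contains at most three joints. The intersection of two cells is zero or a cell.
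\end{lemma}
\begin{proof}
Joints have all coordinates equal to $0$ or $1$, and each bar is spanned by two joints with disjoint supports. This proves the first claim.

For a link $\{u,v\}$, a vector of $\langle u,v\rangle$ proportional to neither $u$ nor $v$ has the same support as $u+v$. This support determines the link. So the bars of two distinct links meet in zero or a joint. A bar $\langle e_0,v\rangle$ meets the bar of a link in zero or $v$, and it meets any other bar through $e_0$ in $e_0$.
\end{proof}

Choose a generic linear map $\alpha:\Q^{I'}\to\Q^4$, so that $\alpha$ is injective on the sum of any two cells. In particular, $\alpha(e_0),\dots,\alpha(e_3)$ form a basis. Identify $\R^4$ with $\HH$. Consider the right $\HH$-vector space $V=\HH^2\otimes_\R\R^4$, with $\HH$ acting on the first factor. Give it the Hermitian form
\[h_0(\xi,\xi)=|\xi|^2-\sqrt2\,|L(\xi)|^2,\qquad\text{where }L\bigl((z_1,z_2)\otimes c\bigr)=cz_1.\]
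This form has signature $(7,1)$. It is defined over $F=\Q(\sqrt2)$, and its Galois conjugate is positive definite. We identify $\VV$ with $\widehat V\oplus Q$.

For $v\in\Q^{I'}$, define $a_v:\HH^2\to V$ by $a_v(z)=z\otimes\alpha(v)$. Then
\begin{equation}\label{eq base gram}
a_u^*a_v=\langle\alpha(u),\alpha(v)\rangle I_2-\sqrt2\,\diag\bigl(\overline{\alpha(u)}\alpha(v),0\bigr).
\end{equation}
For a cell $\tau$, let $U_\tau\subset V$ be spanned by the images of the $a_v$ with $v\in\tau$. The choice of $\alpha$ gives
\begin{equation}\label{eq intersections}
U_\tau\cap U_{\tau'}=U_{\tau\cap\tau'}.
\end{equation}
By \eqref{eq base gram}, $U_\tau$ has signature $(1,1)$ for a joint. It follows that it has signature $(3,1)$ for a bar.

Put $x_i=0$ for $i=0,1,2,3$, and define $x_v$ by linearity in $v\in\Q^{I'}$. For small $\eps\geq0$, set
\[y_v(\zeta)=\bigl(a_v,\ \eps x_v(\zeta)\bigr):M\longrightarrow\widehat V\oplus Q.\]
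If $u$ and $v$ lie in a common cell, then $x_u(\zeta)^*x_v(\zeta)$ is an element of $R_\Q$ determined by $\cS$. Hence
\[G_{uv}=y_u(\zeta)^*y_v(\zeta)\in R\]
is independent of $\zeta$.

These matrices define Hermitian forms $h_\eps$ on the spaces $U_\tau$, compatible with inclusions. For small $\eps$, they have the same signatures as $h_0$. We obtain isometric embeddings
\[f^\zeta_\tau:(\widehat U_\tau,h_\eps)\longrightarrow\VV,\qquad f_\tau^\zeta a_v=y_v(\zeta).\]
Let $\rH_\tau$ be the isometry group of $(U_\tau,h_\eps)$. For a joint $v$ on a bar $\ell$, we embed $\rH_v\subset\rH_\ell$ by letting it act trivially on the orthogonal complement of $U_v$.

The homomorphisms \eqref{eq phi} defined by the $f^\zeta_\tau$ are compatible with these inclusions, and we denote them all by $\varphi_\zeta$. We write $\rho_\zeta$ for the corresponding homomorphisms to $\rG$. For $g\in\rH_\tau$, let $\|g\|$ be its operator norm on $U_\tau$ with respect to the Euclidean norm of $V$.

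\subsection{Compatible congruence lattices}
Let $\eps>0$ be small and rational. Then $h_\eps$ is defined over $F$, and its Galois conjugate is positive definite.

Let $E_\tau$ be the algebra of $F$-rational endomorphisms of $U_\tau$, with the adjoint $\dagger$ defined by $h_\eps$. Extension by zero on the orthogonal complement gives $E_v\subset E_\ell$. The map $c\otimes u\otimes v\mapsto a_uca_v^\dagger$ identifies
\begin{equation}\label{eq E}
E_\ell=(R_\Q\otimes F)\otimes_\Q\ell\otimes_\Q\ell\qquad\text{and}\qquad E_v=(R_\Q\otimes F)\otimes v\otimes v.
\end{equation}
The tensor squares of three pairwise nonproportional vectors in a plane are independent. By Lemma \ref{lem cells}, the sum of the $E_v$ over the joints $v$ of $\ell$ is therefore direct.

We can thus choose full $\mathbb Z$-lattices $\fa_\tau$ in the $\Q$-vector spaces $E_\tau$, stable under $\dagger$, such that
\begin{equation}\label{eq primitive}
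\fa_\ell\cap\bigoplus_{v\subset\ell}E_v=\bigoplus_{v\subset\ell}\fa_v.
\end{equation}
Indeed, choose the $\fa_v$ first, and for each $\ell$ add a lattice in a $\dagger$-stable complement.

For a positive integer $N$, put
\[\Lambda_\tau=\rH_\tau\cap(1+N\fa_\tau).\]
We always take $N$ divisible enough that $N\fa_\tau\fa_\tau\subset\fa_\tau$. Then $\Lambda_\tau$ is an arithmetic subgroup of $\rH_\tau$. It is a uniform lattice, because the Galois conjugate group is compact \cite{BHC}. By \eqref{eq primitive}, $\Lambda_\ell\cap\rH_v=\Lambda_v$.

\begin{proposition}\label{prop separation}
Let $T>0$. For all sufficiently divisible $N$, the following hold.
\begin{enumerate}
\item Every nontrivial $\gamma\in\Lambda_\tau$ satisfies $\|\gamma\|>T$.
\item Let $u,v$ be joints of a bar $\ell$, possibly equal. If $\gamma\in\Lambda_\ell$ and $\|b\gamma b'\|\leq T$ for some $b\in\rH_u$ and $b'\in\rH_v$, then $\gamma\in\Lambda_u\Lambda_v$.
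\end{enumerate}
\end{proposition}
\begin{proof}
A finitely generated subgroup $\fa$ of an $F$-vector space is discrete under the pair of real embeddings of $F$. So an element of $N\fa$ satisfying fixed bounds at both embeddings is zero once $N$ is large. The Galois conjugate of $\gamma$ lies in a fixed compact group. Applying this observation to $\gamma-1$ proves (1).

For (2), let $\pi_u$ be the orthogonal projection of $U_\ell$ onto $U_u$, and put
\[\Phi(g)=(1-\pi_u)(g-1)(1-\pi_v).\]
Then $\Phi(\gamma)=\Phi(b\gamma b')$, which is bounded in terms of $T$. The same observation gives $\Phi(\gamma)=0$, that is,
\begin{equation}\label{eq block}
(1-\pi_u)\gamma\xi=(1-\pi_u)\xi\qquad\text{for all }\xi\in U_v^\perp.
\end{equation}

Suppose $u=v$, and let $\xi\in U_v^\perp$ be $F$-rational. By \eqref{eq block}, $\gamma\xi=\xi+\eta$ with $\eta\in U_v$. Comparing norms shows that $\eta$ is isotropic. The form has no nonzero $F$-rational isotropic vectors, so $\eta=0$. Thus $\gamma\in\Lambda_\ell\cap\rH_v=\Lambda_v$.

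Suppose $u\neq v$. Since $U_u+U_v=U_\ell$, the map $\pi_u:U_v^\perp\to U_u$ is bijective. By \eqref{eq block}, the rule $\pi_u\xi\mapsto\pi_u\gamma\xi$ defines an $F$-rational isometry $\gamma_1\in\rH_u$ which agrees with $\gamma$ on $U_v^\perp$. So $\gamma=\gamma_1\gamma_2$ with $\gamma_2\in\rH_v$.

It remains to check integrality. In the identity
\[\gamma-1=(\gamma_1-1)+(\gamma_2-1)+(\gamma_1-1)(\gamma_2-1),\]
the three terms are the components of $\gamma-1$ along $u\otimes u$, $v\otimes v$ and $u\otimes v$ in \eqref{eq E}. Hence the first two lie in $(N/m)\fa_u$ and $(N/m)\fa_v$, for an integer $m$ independent of $N$. The third then lies in $(N/m)^2\fa_u\fa_v$, which is contained in $N\fa_\ell$ for sufficiently divisible $N$. So the sum of the first two lies in $N\fa_\ell$. Now \eqref{eq primitive} gives $\gamma_1\in\Lambda_u$ and $\gamma_2\in\Lambda_v$.
\end{proof}

\subsection{The amalgam}

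\begin{definition}
The group $\Gamma$ is the quotient of the free product of all the $\Lambda_\tau$ obtained by identifying $\Lambda_v$ with its image in $\Lambda_\ell$ whenever $v\subset\ell$.
\end{definition}

There are no extra generators for cycles of the configuration. The group $\Gamma$ is finitely generated and does not depend on $\zeta$. The homomorphisms defined above assemble into representations
\[\varphi_\zeta:\Gamma\longrightarrow\rU(\VV)\qquad\text{and}\qquad\rho_\zeta:\Gamma\longrightarrow\rG.\]
They are continuous in $\zeta$ and have the same adjoint action on $\fg$.

\begin{definition}
A pair $(g,g')\in\rH_\tau\times\rH_{\tau'}$ is \emph{reduced} if either $\tau\cap\tau'=0$, or $\tau$ and $\tau'$ are bars meeting in a joint $v$ and $\|g\|\leq\|gb\|$ for all $b\in\rH_v$.
\end{definition}

\begin{proposition}\label{prop normal form}
Let $T\geq2$, and let $N$ be as in Proposition \ref{prop separation}. There is a constant $C'$ with the following property. For every nontrivial $\gamma\in\Gamma$, there are $m\geq1$, cells $\tau_1,\dots,\tau_m$ and elements $g_i\in\rH_{\tau_i}$ such that:
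\begin{enumerate}
\item $\varphi_\zeta(\gamma)=\varphi_\zeta(g_1)\cdots\varphi_\zeta(g_m)$ for all $\zeta$;
\item $\|g_i\|>T$, and every pair $(g_i,g_{i+1})$ is reduced;
\item $|\gamma|\leq C'\sum_i\log\|g_i\|$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $\gamma=\gamma_1\cdots\gamma_m$ with $\gamma_i\in\Lambda_{\tau_i}$. First minimize the number of bars among the $\tau_i$, and then minimize $m$. Then no $\gamma_i$ is trivial, and of two consecutive cells neither contains the other. Moreover, if $\tau_i$ is a bar, then $\gamma_i\notin\Lambda_u\Lambda_v$ for all joints $u,v\subset\tau_i$. By Lemma \ref{lem cells}, consecutive cells either meet in zero or are bars meeting in a joint $v_i$.

Define $b_0,\dots,b_m$ inductively. Put $b_i=1$ if $i=0$, if $i=m$, or if $\tau_i\cap\tau_{i+1}=0$. Otherwise choose $b_i\in\rH_{v_i}$ minimizing $\|b_{i-1}\gamma_ib_i^{-1}\|$; the minimum exists because the norm is proper. Set $g_i=b_{i-1}\gamma_ib_i^{-1}$. Then (1) holds by cancellation, the pairs are reduced by construction, and $\|g_i\|>T$ by Proposition \ref{prop separation}.

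By cocompactness, write $b_i=\kappa_i\lambda_i$ with $\lambda_i\in\Lambda_{v_i}$ and $\kappa_i$ in a fixed compact set. Take $\kappa_i=\lambda_i=1$ when no joint is involved. Then $\gamma$ is the product of the elements
\[\lambda_{i-1}\gamma_i\lambda_i^{-1}=\kappa_{i-1}^{-1}g_i\kappa_i\in\Lambda_{\tau_i}.\]
In a uniform lattice, word length is bounded by a constant times $1+\log\|\cdot\|$. This gives (3).
\end{proof}

\section{Anosov representations of the amalgam}\label{sec anosov}

\subsection{Uniform transversality}
The constants in the next lemma do not involve the lattices.

\begin{lemma}\label{lem transverse}
There are $C,T_0,\eps_0>0$ and $\delta\in(0,1]$ such that the following hold for all $\eps\in[0,\eps_0]$ and $\zeta\in Z$.
\begin{enumerate}
\item If $g\in\rH_\tau$ and $\|g\|\geq T_0$, the singular values of $\varphi_\zeta(g)$ satisfy
\[C^{-1}\|g\|\leq\sigma_k\leq\sigma_1\leq C\|g\|,\qquad\sigma_{k+1}\leq C.\]
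\item If $(g,g')$ is reduced and $\|g\|,\|g'\|\geq T_0$, then on $\wedge^kW$ we have
\[\|{\wedge^k}(\varphi_\zeta(g)\varphi_\zeta(g'))\|\geq\delta\,\|{\wedge^k}\varphi_\zeta(g)\|\,\|{\wedge^k}\varphi_\zeta(g')\|.\]
\end{enumerate}
\end{lemma}
\begin{proof}
By the Cartan decomposition in real rank one, $g=P+O(1)$, where $P$ has quaternionic rank one. Hence $\varphi_\zeta(g)=f_\tau^\zeta P(f_\tau^\zeta)^*+O(1)$. The first term has rank $k$ on $W$, and its nonzero singular values are comparable to $\|P\|$. These estimates are uniform, because $(\eps,\zeta)$ ranges over a compact set. This proves (1).

If (2) fails for every choice of constants, we find $\eps_j\to0$, points $\zeta_j$, and reduced pairs $(g_j,g'_j)$ with norms tending to infinity, such that
\begin{equation}\label{eq contradiction}
\frac{\|{\wedge^k}(\varphi_{\zeta_j}(g_j)\varphi_{\zeta_j}(g'_j))\|}{\|g_j\|^k\|g'_j\|^k}\longrightarrow0.
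\end{equation}
After passing to a subsequence, the cells $\tau,\tau'$ are fixed, $g_j/\|g_j\|\to P$, and $g'_j/\|g'_j\|\to P'$.

With respect to $h_0$ we have $P^*P=PP^*=0$, and likewise for $P'$. Isotropic subspaces of $V$ have dimension at most one. So $P=\xi\eta^*$ and $P'=\xi'\eta'^*$, for nonzero isotropic vectors $\xi,\eta\in U_\tau$ and $\xi',\eta'\in U_{\tau'}$.

We claim that $\eta$ and $\xi'$ are not proportional. Otherwise, by \eqref{eq intersections}, the cells meet in a joint $v$ and $\eta\in U_v$. Choose an isometry $b$ of $(U_v,h_0)$ with $b\eta=2\eta$. Then $Pb=P/2$. Choose isometries $b_j$ of $(U_v,h_{\eps_j})$ converging to $b$. We get $\|g_jb_j\|/\|g_j\|\to1/2$, which is impossible for reduced pairs. This proves the claim.

In signature $(7,1)$, nonproportional isotropic vectors are not orthogonal. So $\eta^*\xi'$ is a nonzero quaternion. As $\eps\to0$, the embeddings $f^\zeta_\tau$ converge to the inclusions $\widehat U_\tau\subset\widehat V\subset\VV$, uniformly in $\zeta$. Therefore
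\[\frac{\varphi_{\zeta_j}(g_j)\varphi_{\zeta_j}(g'_j)}{\|g_j\|\,\|g'_j\|}\longrightarrow\xi(\eta^*\xi')\eta'^*.\]
The limit has rank $k$ on $W$, contradicting \eqref{eq contradiction}.
\end{proof}

We also need an elementary form of the avalanche principle of Goldstein--Schlag \cite{GS}.

\begin{lemma}\label{lem avalanche}
Let $0<\delta\leq1$, and let $A_1,\dots,A_m$ be nonzero operators on a Euclidean space. Suppose that $\sigma_2(A_i)\leq\frac{\delta^2}{20}\|A_i\|$ and $\|A_iA_{i+1}\|\geq\delta\|A_i\|\|A_{i+1}\|$ for all $i$. Then
\[\|A_1\cdots A_m\|\geq(\delta/2)^m\prod_i\|A_i\|.\]
\end{lemma}
\begin{proof}
Normalize so that $\|A_i\|=1$, and put $\kappa=\delta^2/20$. Write $A_i=u_iv_i^{\mathsf T}+R_i$, where $u_i,v_i$ are unit vectors, $\|R_i\|\leq\kappa$, and the image of $R_i$ is orthogonal to $u_i$. Then $|\langle v_{i-1},u_i\rangle|\geq\delta-3\kappa$.

Let $z$ be a unit vector with $s=|\langle v_i,z\rangle|\geq\delta/2$. Then $|R_iz|\leq\delta s/10$, so $s\leq|A_iz|\leq\frac{11}{10}s$. Moreover,
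\[|\langle v_{i-1},A_iz\rangle|\geq\bigl(\delta-3\kappa-\tfrac{\delta}{10}\bigr)s\geq\tfrac34\delta s\geq\tfrac\delta2|A_iz|.\]
Start with $z=v_m$ and apply this for $i=m,m-1,\dots,1$.
\end{proof}

\subsection{Discreteness and faithfulness}
From now on, fix a small rational $\eps\in(0,\eps_0]$.

\begin{theorem}\label{thm anosov}
For sufficiently divisible $N$, the group $\Gamma$ is torsion-free and word hyperbolic, and $\rho_\zeta$ is faithful and Anosov for every $\zeta\in Z$.
\end{theorem}
\begin{proof}
Put $c=(\delta/2)^2C^{-4k}$ and $T=\max\{2,\,T_0,\,20C^2/\delta^2,\,c^{-2}\}$. Choose $N$ as in Proposition \ref{prop separation}.

For $\gamma\neq1$, take $g_1,\dots,g_m$ from Proposition \ref{prop normal form}. The ratio of the second to the first singular value of $\wedge^k\varphi_\zeta(g_i)$ is $\sigma_{k+1}/\sigma_k\leq C^2/T$. So Lemma \ref{lem avalanche} applies to these operators. Writing $X=\varphi_\zeta(\gamma)$, we obtain
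\[\|{\wedge^k}X\|\geq\prod_i\tfrac\delta2C^{-k}\|g_i\|^k,\qquad
\|{\wedge^{k-1}}X\|\,\|{\wedge^{k+1}}X\|\leq\prod_iC^{2k}\|g_i\|^{2k-1}.\]
The second bound follows from submultiplicativity and Lemma \ref{lem transverse}(1). Hence
\[\frac{\sigma_k(X)}{\sigma_{k+1}(X)}=\frac{\|{\wedge^k}X\|^2}{\|{\wedge^{k-1}}X\|\,\|{\wedge^{k+1}}X\|}\geq\prod_ic\|g_i\|\geq\prod_i\|g_i\|^{1/2}\geq e^{|\gamma|/(2C')}>1.\]
Thus $\varphi_\zeta$ and $\rho_\zeta$ are faithful, and Theorem \ref{thm dominated} applies.

For torsion we use Selberg's argument. Fix $\zeta$. The real matrix entries of the operators in $f^\zeta_\tau\fa_\tau(f^\zeta_\tau)^*$ generate a finitely generated subring $\mathcal O\subset\R$, independent of $N$. The group $\varphi_\zeta(\Gamma)$ lies in the congruence subgroup of level $N$ over $\mathcal O$. All but finitely many primes are noninvertible in $\mathcal O$. If such a prime divides $N$, the order of any torsion element of this subgroup is a power of that prime. Taking $N$ divisible by two such primes makes $\Gamma$ torsion-free.
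\end{proof}

\subsection{Zariski density}

\begin{proposition}\label{prop dense}
Every $\rho_\zeta$ is Zariski dense.
\end{proposition}
\begin{proof}
We omit $\zeta$. Let $\mathfrak l$ be the Lie algebra of the real Zariski closure of $\varphi(\Gamma)$. By Borel density, $\mathfrak l$ contains the image of the Lie algebra of each $\rH_\tau$. So it contains
\[y_ucy_v^*-y_vc^*y_u^*\qquad\text{for $c\in R$ and $u,v$ in a common cell}.\]
Taking $u,v\in\{e_0,\dots,e_3\}$ gives $\mathfrak{sp}(V)\subset\mathfrak l$.

For $X:\widehat V\to Q$, put $\psi(X)=X-X^*\in\mathfrak u(\VV)$. Let
\[\mathcal M=\{z\in\Hom_D(M,Q)\mid\psi(za^*)\in\mathfrak l\text{ for all $\HH$-linear }a:\HH^2\to V\}.\]
This is a right $R$-module. For $i\in I$, the joint $e_i$ shares a bar with each of $e_0,\dots,e_3$. Subtracting elements of $\mathfrak{sp}(V)$ from the displayed elements shows that $x_i\in\mathcal M$.

Let $z,z_1,z_2\in\mathcal M$ and $a':\HH^2\to V$. Choose $a:\HH^2\to V$ with $a^*a=1$ and $a^*a'=0$. A direct computation gives
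\[\bigl[[\psi(z_1a^*),\psi(z_2a'^*)],\psi(za^*)\bigr]=\psi(zz_1^*z_2a'^*).\]
Hence $zz_1^*z_2\in\mathcal M$. By (P1), $\mathcal M$ is a right $A$-module containing a jointly surjective family of maps. Since $M$ is free, $\mathcal M=\Hom_D(M,Q)$.

So $\mathfrak l$ contains $\mathfrak p=\psi(\Hom_D(\widehat V,Q))$. This is the $(-1)$-eigenspace of an involution of $\mathfrak u(\VV)$, so $\mathfrak p+[\mathfrak p,\mathfrak p]$ is an ideal. It is not central, and therefore contains the simple algebra $\fg$.
\end{proof}

\section{The universality theorem}\label{sec main}

Fix $N$ as in Theorem \ref{thm anosov}. Zariski dense representations are reductive, so we have a continuous map
\[\Psi:Z\longrightarrow\cX(\Gamma,\rG),\qquad\zeta\longmapsto[\rho_\zeta].\]
We abbreviate $y_{e_i}$, $a_{e_i}$ and $G_{e_0v}$ to $y_i$, $a_i$ and $G_{0v}$.

\subsection{The map $\Psi$ is injective}

\begin{proposition}\label{prop injective}
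If $\rho_\zeta$ and $\rho_{\zeta'}$ are conjugate in $\rG$, then $\zeta=\zeta'$.
\end{proposition}
\begin{proof}
Since $\rG$ is connected, some $g\in\rU(\VV)$ has the same adjoint action as the conjugating element. By Lemma \ref{lem commutant}, $f_\tau^{\zeta'}=gf_\tau^\zeta b_\tau$ for each cell $\tau$, with $b_\tau\in\rU(B)$. Restriction gives $b_v=b_\ell$ whenever $v\subset\ell$. Every joint shares a bar with $e_0$, so all the $b_\tau$ equal a single element $b$.

Thus $y_i(\zeta')=gy_i(\zeta)b$ for all $i\in I'$. The indices $0,\dots,3$ show that $g$ preserves $\widehat V$, and hence $Q$. Projecting to $Q$ gives $x(\zeta')=g|_Q\,x(\zeta)b$. Now apply (P3).
\end{proof}

\subsection{The map $\Psi$ is open}
A representation determines the embedding of each bar only up to $\rU(B)$. This could create extra deformations around cycles of the configuration. The joint $e_0$ and the third joint on each link are there to rule this out.

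\begin{proposition}\label{prop open}
Every representation $\rho:\Gamma\to\rG$ close to $\rho_\zeta$ is conjugate to $\rho_{\zeta'}$ for some $\zeta'$ close to $\zeta$.
\end{proposition}
\begin{proof}
By Theorem \ref{thm rigidity}, for each bar $\ell$ there is an isometric embedding $f'_\ell$, close to $f_\ell^\zeta$, such that $\rho=\rho_{f'_\ell}$ on $\Lambda_\ell$. If two bars share a joint, Lemma \ref{lem commutant} shows that their embeddings differ on that joint by an element of $\rU(B)$. This element is close to $1$.

Multiply the embeddings of the bars $\langle e_0,v\rangle$ by such elements, so that they all agree on the joint $e_0$. Let $y'_0$ be their common composite with $a_0$. For every other joint $v$, put $y'_v=f'_{\langle e_0,v\rangle}a_v$. Then $y'_v$ is close to $y_v(\zeta)$, and
\[y_0'^*y'_v=G_{0v}=a_0^*a_v,\qquad y_v'^*y'_v=G_{vv}.\]

Let $\{u,v\}$ be a link, let $\ell=\langle u,v\rangle$, and let $w=u+v$. There are $b_u,b_v,b_w\in\rU(B)$ with $f'_\ell a_u=y'_ub_u$, and likewise for $v$ and $w$. By linearity,
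\[y'_wb_w=y'_ub_u+y'_vb_v.\]
Multiplying on the left by $y_0'^*$ gives
\[G_{0u}(b_u-b_w)+G_{0v}(b_v-b_w)=0.\]
By \eqref{eq base gram}, $a_0^*a_v$ is an injective real linear function of $\alpha(v)$. So $G_{0u}$ and $G_{0v}$ are linearly independent over $\R$, and \eqref{eq tensor} forces $b_u=b_v=b_w$.

After multiplying $f'_\ell$ by $b_w^{-1}$, we therefore have $f'_\ell a_v=y'_v$ for every joint $v$ of every bar $\ell$. In particular, for every link,
\begin{equation}\label{eq linkage}
y'_{u+v}=y'_u+y'_v\qquad\text{and}\qquad y_u'^*y'_v=G_{uv}.
\end{equation}

The frames $(y'_0,\dots,y'_3)$ and $(a_0,\dots,a_3)$ have the same invertible Gram matrix. By Lemma \ref{lem local}(1), we may assume that they are equal, after conjugating by an element of $\rU(\VV)$ close to $1$. Such an element is a central element times the exponential of an element of $\fg$. So this conjugation is realized in $\rG$.

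For $i\in I$, the products of $y'_i$ with $a_0,\dots,a_3$ are prescribed. Hence $y'_i=(a_i,\eps x'_i)$ for some $x'_i:M\to Q$. By \eqref{eq linkage} and the identities $y_v'^*y'_v=G_{vv}$, the family $x'$ solves $\cS$. It is close to $x(\zeta)$, so (P2) gives $x'=gx(\zeta')b$.

Let $b_V$ denote the action of $b$ on $\widehat V$, so that $a_vb=b_Va_v$. Then
\[y'_v=(b_V^{-1}\oplus g)\,y_v(\zeta')\,b\]
for every joint $v$. The element $b_V^{-1}\oplus g\in\rU(\VV)$ is close to $1$, and right multiplication by $b$ does not change the associated homomorphisms. Since the $\Lambda_\ell$ generate $\Gamma$, the representation $\rho$ is conjugate in $\rG$ to $\rho_{\zeta'}$.
\end{proof}

\subsection{The main theorem and its consequences}

\begin{theorem}\label{thm main}
Let $\rG$ be a connected simple Lie group with finite center which has real rank at least $100$, or is locally isomorphic to $\Sp(p,q)$ with $p\geq10$ and $q\geq1$. Let $Z$ be a compact connected component of a real algebraic set. If $\rG$ is complex, assume that $Z$ is a point.

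Then there is a torsion-free word hyperbolic group $\Gamma$ such that $\cX(\Gamma,\rG)$ has a connected component homeomorphic to $Z$, all of whose points are faithful, Anosov and Zariski dense.
\end{theorem}
\begin{proof}
Present $Z$ by Theorem \ref{thm gram}, and construct $\Gamma$ and $\Psi$ as above. By Propositions \ref{prop injective} and \ref{prop open}, the continuous map $\Psi$ is injective and open. Its image is closed, since $Z$ is compact and $\cX(\Gamma,\rG)$ is Hausdorff \cite{RS}. As $Z$ is connected, the image is a connected component. The remaining assertions are Theorem \ref{thm anosov} and Proposition \ref{prop dense}.
\end{proof}

\begin{corollary}\label{cor classification}
The three conditions of Theorem B are equivalent.
\end{corollary}
\begin{proof}
By Nash's theorem \cite{Nash}, a closed connected smooth manifold is diffeomorphic to a component of a real algebraic set. So (1) implies (3). Clearly (3) implies (2). If $\rG$ is complex, then $\cX(\Gamma,\rG)$ is a complex affine variety, and its compact connected components are points. So (2) implies (1).
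\end{proof}

\begin{corollary}\label{cor rigid}
Every connected simple Lie group with finite center and real rank at least $100$ contains a torsion-free, Zariski dense, locally rigid Anosov subgroup.
\end{corollary}
\begin{proof}
Take $Z$ to be a point. Local rigidity is Proposition \ref{prop open}.
\end{proof}

\begin{remark}
The group $\Gamma$ does not split over a finite or virtually cyclic subgroup. Indeed, in an action on a tree without inversions, each $\Lambda_\ell$ fixes a vertex by property (T). If the edge stabilizers are finite or virtually cyclic, no $\Lambda_v$ fixes an edge. So bars sharing a joint fix the same vertex, and $\Gamma$ has a fixed point.
\end{remark}

\end{document}
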